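\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Div}{div}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Boundary rigidity in dimension three]{Boundary rigidity of negatively-curved asymptotically hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

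\begin{document}

\begin{abstract}
We prove that a negatively-curved asymptotically hyperbolic three-manifold is determined by its renormalized marked boundary distance. There is no assumption on the topology, on the pinching, or on the closeness of the metrics. We deduce the same statement for compact manifolds with convex boundary, and global lens rigidity theorems in the presence of trapped geodesics. The main tool is a sharp inequality on the focal points of wave fronts.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $\overline M$ be a smooth compact connected manifold with non-empty boundary and interior $M$. A metric $g$ on $M$ is \textit{asymptotically hyperbolic} if, for a boundary defining function $\rho$, the tensor $\rho^2g$ extends to a smooth metric on $\overline M$ for which $|d\rho|=1$ on $\partial M$. Every metric $h$ conformal to $\rho^2 g|_{T\partial M}$ determines collar coordinates $(\rho,y)$ in which
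\be \label{eq:normal} g=\frac{d\rho^2+h_\rho}{\rho^2},\qquad h_0=h. \ee
Consider a piecewise smooth curve $c$ which meets $\partial M$ only at its endpoints $p,q$, and orthogonally. Following Graham, Guillarmou, Stefanov and Uhlmann \cite{ggsu}, its \textit{renormalized length} is
\[ L(c):=\lim_{\eps\to0}\ \mathrm{length}(c\cap\{\rho\geq\eps\})+2\ln\eps. \]
The \textit{renormalized marked boundary distance} $D(p,q,[c])$ is the infimum of $L$ over the homotopy class of $c$. We view it as a function of two distinct points of $\partial\wt M$, the boundary of the universal cover of $\overline M$. If $g$ has no conjugate points, the infimum is attained by any geodesic in the class. In negative curvature each class contains exactly one geodesic.

Lefeuvre \cite{le1} showed that $D$ determines a negatively-curved asymptotically hyperbolic surface. We prove this in dimension three, with a curvature assumption on only one of the metrics. We say that \textit{trapping is negligible} if almost every geodesic, for the Liouville measure, reaches the boundary in both time directions. This always holds in negative curvature \cite{ggsu}.

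\begin{theo}\label{th:main}
Let $g_1,g_2$ be asymptotically hyperbolic metrics on a three-manifold $M$. Suppose that $g_1$ has negative curvature, and that $g_2$ has no conjugate points and negligible trapping. If $D_1=D_2$ for some choice of boundary metrics $h_1,h_2$, then $\Psi^*g_2=g_1$ for a smooth diffeomorphism $\Psi$ of $\overline M$ which fixes $\partial M$ pointwise.
\end{theo}

On a compact manifold with boundary, the marked boundary distance is the infimum of the ordinary length over a homotopy class of curves joining two boundary points.

\begin{theo}\label{th:compact}
Let $g_1,g_2$ be metrics with strictly convex non-empty boundary on a compact connected three-manifold. Suppose that $g_1$ has negative curvature, and that $g_2$ has no conjugate points and negligible trapping. If their marked boundary distances agree, then they are isometric by a diffeomorphism which fixes the boundary pointwise.
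\end{theo}

The marking cannot be observed directly from the boundary. What one observes are the \textit{lens data}: the metric induced on the boundary and, for each incoming vector, the exit time and the exit vector when they exist. In two situations these suffice, and the topology need not be known in advance.

\begin{theo}\label{th:lens}
Let $(M_1,g_1)$ and $(M_2,g_2)$ be compact connected negatively-curved three-manifolds with the same non-empty strictly convex boundary and the same lens data. Assume one of the following:
\begin{enumerate}
\item $\partial\wt M_1$ has at most two components (for instance, $M_1$ is a handlebody or the product of a closed surface with an interval);
\item each metric has sectional curvatures in an interval $[-b^2,-a^2]$ with $b<2a$.
\end{enumerate}
Then there is an isometry from $M_1$ to $M_2$ which is the identity on the boundary.
\end{theo}

These problems are the analogues with boundary of the marked length spectrum conjecture of Burns and Katok \cite{bk}, and they are well understood on surfaces. The theorem of Otal \cite{ot} and Croke \cite{cr} was adapted to compact surfaces with boundary by Guillarmou and Mazzucchelli \cite{gm}, whose hypotheses are those of Theorem \ref{th:compact}, and then to the asymptotically hyperbolic setting in \cite{le1}. The curvature assumption was later replaced by hyperbolicity of the flow \cite{glp,el}.

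In higher dimension, Stefanov, Uhlmann and Vasy \cite{suv} proved boundary and lens rigidity for compact manifolds with a strictly convex foliation. This covers the simply connected case of Theorem \ref{th:compact}, but such a foliation cannot enter the convex core of a manifold with topology. Regions of hyperbolic space and their perturbations are treated in \cite{bcg,bi}. For general metrics with trapping, the earlier results known to us are local: marked boundary rigidity \cite{le2} and lens rigidity \cite{cgl} hold among metrics close to a given one. For asymptotically hyperbolic metrics, \cite{ggsu} determines the Taylor series at infinity and treats analytic metrics and non-trapping deformations. Humbert and Mu\~noz-Thon \cite{hm} recently studied rigidity within a conformal class.

Our proof uses the dimension in an essential way, in Section \ref{sect:area}, and gives no result in dimension four or more. We have also not been able to remove the alternative (1) or (2) from Theorem \ref{th:lens}; it serves only to recover the marking.

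\subsection{Outline of the proof}

Otal's argument compares the angles at which two geodesics cross. In dimension three, the $g_1$-geodesics which correspond to two crossing $g_2$-geodesics need not meet. We therefore use all the $g_2$-geodesics through a point $x$ at once. The corresponding $g_1$-geodesics are the normals of a wave front, and each carries two focal points. In Section \ref{sect:geo} we attach to such a front a density $\mu$, which measures the solid angle of the rays between their focal points.

In Section \ref{sect:conj} we follow the focal points as $x$ moves along a geodesic. The resulting differential inequality says that $\mu$ is, on average, at least the round area density of the unit sphere at $x$. Equality forces the fronts to be points. This step is modelled on Croke's argument for surfaces \cite{cr}.

The main step is the opposite bound: the mass of $\mu$ is at most $4\pi$ (Theorem \ref{th:focal}). In Section \ref{sect:mono} we describe the front by a family of functions on a two-sphere, whose critical points at $y$ are the rays through $y$. Because of trapping this family is a priori only $\mathcal C^{1,1}$. The regularity argument is close to the use of Minty's trick in optimal transport \cite{mpw}.

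Between its two focal points a ray is a saddle. As in persistent homology \cite{elz}, a saddle either merges two components of a sublevel set or closes a loop. In Section \ref{sect:area} we observe that the type changes at most once along each ray, and that the changes occur in pairs, for two rays through the same point. This pairing gives a sign to the flux of the Einstein tensor, and the Gauss--Bonnet formula yields the bound.

Theorem \ref{th:main} is proved in Section \ref{sect:end}, and the other two theorems in Section \ref{sect:compact}.

\section{Geometric preliminaries}\label{sect:geo}

We write $\varphi_t$ for the geodesic flow, $X$ for its generator, $\gamma_v$ for the geodesic with initial vector $v$, and $\pi$ for the projection on the base. The kernel at $v$ of the contact form $\lambda$ is identified with the symplectic space of normal Jacobi fields along $\gamma_v$. The vertical space $\cV_v$ consists of the fields with $J(0)=0$.

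\subsection{Coordinates at infinity}

Let $g$ be asymptotically hyperbolic without conjugate points. We work on $\wt M$, where every geodesic is minimizing. The following facts come from the description of the flow in \cite[Section 2]{ggsu}.

The sets $\{\rho\geq\eps\}$ are strictly convex for small $\eps$. If $\rho(v)$ is small and $d\rho(v)\geq0$, then
\be\label{eq:decay} \rho(\varphi_{-s}v)\leq C\rho(v)e^{-s},\qquad s\geq0. \ee
Let $\cW\subset S\wt M$ be the open set of vectors whose geodesic comes from a point $p\in\partial\wt M$. Such a geodesic is smooth up to $p$ and orthogonal to the boundary. The $dy$-component of its covector has a limit $\eta\in T_p^*\partial\wt M$. Let
\[ t(v):=\lim_{s\to+\infty}\ s+\ln\rho(\varphi_{-s}v) \]
be the renormalized length of the backward ray. Then $(p,\eta,t):\cW\to T^*\partial\wt M\times\R$ is a diffeomorphism, and
\be\label{eq:contact} X=\partial_t,\qquad \lambda=dt+\eta\cdot dp. \ee
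The lines $\{y=p\}$ of (\ref{eq:normal}) are the geodesics with $\eta=0$, and $\rho=e^t$ along them.

\begin{lemm}\label{lem:vertical}
Along an orbit in $\cW$, the vertical space at time $t$ is a graph $\{\dot\eta=A(t)\dot p\}$, with $A(t)$ symmetric. If $J$ is the Jacobi field which vanishes at time $t$ and has component $\dot p$, then $A'(t)(\dot p,\dot p)=|J'(t)|^2$.
\end{lemm}

\begin{proof}
A Jacobi field with $\dot p=0$ is $\cO(\rho)$, so it decays exponentially in the past. If it also vanishes at time $t$, extend it by zero to later times. The extension annihilates the index form, which is non-negative. It is therefore a smooth Jacobi field, hence zero. This gives the graph, and $A$ is symmetric because $\cV$ is Lagrangian.

Let $J_t$ be the field vanishing at time $t$ with a fixed component $\dot p$. Then $(\partial_tJ_t)(t)=-J_t'(t)$. We obtain the formula by computing $d\lambda(\partial_tJ_t,J_t)$ first at time $t$, and then with (\ref{eq:contact}).
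\end{proof}

\subsection{The focal density}\label{ssect:focal}

Let $N$ be a complete simply connected three-manifold with sectional curvatures $-b^2\leq K\leq-a^2<0$, whose curvature tensor has bounded derivatives of all orders.

Let $\Lambda$ be a Lagrangian plane of normal Jacobi fields along a geodesic. A \textit{focal time} is a time at which some non-zero $J\in\Lambda$ vanishes. Its multiplicity is the dimension of the space of such fields. The quadratic form $\langle J(t),J'(t)\rangle$ on $\Lambda$ is strictly increasing in $t$, so there are at most two focal times, counted with multiplicity. If there are two, $t_1\leq t_2$, we define the \textit{focal density} on $\Lambda$ by
\be \mu(J_1,J_2):=\min_{t_1\leq t\leq t_2}|J_1'(t)\wedge J_2'(t)|. \ee
Otherwise we set $\mu:=0$. On a fiber $S_yN$, this is the round area density.

\begin{lemm}\label{lem:product}
Let $t_1<t_2$, and let $J_1,J_2\in\Lambda$ vanish at $t_1,t_2$ respectively. Then
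\[ \mu(J_1,J_2)\geq|J_1'(t_1)|\,|J_2'(t_2)|. \]
\end{lemm}

\begin{proof}
Fix $t\in(t_1,t_2)$ and set $l_j:=|t-t_j|$, $r_j:=|J_j'(t_j)|$, $e_j:=J_j'(t)$. Let $S_j$ be the inverse of the shape operator at $\gamma(t)$ of the sphere centered at $\gamma(t_j)$. We regard it as a quadratic form. Then $0<S_j\leq l_j$, $J_1(t)=S_1e_1$ and $J_2(t)=-S_2e_2$. Since $|J_j|$ is convex,
\[ S_j(e_j)=|\langle J_j(t),J_j'(t)\rangle|\geq l_jr_j^2. \]
The Lagrangian condition says that $e_1$ and $e_2$ are orthogonal for $S:=S_1+S_2$. Hence $S(e_1)S(e_2)=|e_1\wedge e_2|^2\det S$.

By simultaneous diagonalization, there are covectors $\nu_1,\nu_2$ and numbers $1>\alpha_1\geq\alpha_2>0$ such that
\[ S_1=\alpha_1\nu_1^2+\alpha_2\nu_2^2,\qquad S_2=(1-\alpha_1)\nu_1^2+(1-\alpha_2)\nu_2^2. \]
Thus $S_1\leq\alpha_1S$ and $S_2\leq(1-\alpha_2)S$. Moreover $\alpha_1|\nu_1|^2\leq l_1$ and $(1-\alpha_2)|\nu_2|^2\leq l_2$. As $\det S\leq|\nu_1|^2|\nu_2|^2$, we get
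\[ r_1^2r_2^2\leq\frac{\alpha_1(1-\alpha_2)}{l_1l_2}S(e_1)S(e_2)\leq\frac{S(e_1)S(e_2)}{\det S}=|e_1\wedge e_2|^2. \qedhere\]
\end{proof}

\section{Construction of the conjugacy $\Phi$}\label{sect:conj}

We assume the hypotheses of Theorem \ref{th:main} and set $N:=(\wt M,g_1)$. The boundary $\partial\wt M$ is an open dense subset of the sphere at infinity $\partial_\infty N$. The two metrics are bi-Lipschitz equivalent, so the $g_2$-geodesics are uniform quasi-geodesics of $N$.

\subsection{Reducing the problem}

Let $\Phi:\cW_2\to\cW_1$ be the map which is the identity in the coordinates $(p,\eta,t)$. It is a diffeomorphism which commutes with $\pi_1(M)$, conjugates the flows and preserves the contact forms. The set $\cU:=\cW_2\cap(-\cW_2)$ of untrapped vectors is open and has full measure.

For $y\in N$ and $p\in\partial\wt M$, let $b_p(y)$ be the renormalized length of the $g_1$-ray from $y$ to $p$. It is a Busemann function centered at $p$, and it is smooth in $(p,y)$ by Lemma \ref{lem:vertical}. We have
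\be\label{eq:d1} D_1(p,q)=\min_N\,(b_p+b_q). \ee
The minimum is attained along a geodesic and is transversally non-degenerate. Hence $D_1$ is smooth.

\begin{lemm}\label{lem:flip}
For $v\in\cU$, the geodesics of $v$ and $\Phi(v)$ have the same endpoints, and $\Phi(-v)=-\Phi(v)$.
\end{lemm}

\begin{proof}
Let $p,q$ be the endpoints of $\gamma_v$. By Lemma \ref{lem:vertical}, the initial point $p'$ is a local coordinate near $v$ on the fiber through $v$. On this fiber $t$ is thus a function $t(p')$, and $dt=-\eta\cdot dp'$ by (\ref{eq:contact}). Broken geodesics give
\[ D_1(p',q)=D_2(p',q)\leq t(p')+t(-v), \]
with equality at $p'=p$. Hence $\eta(v)=-\partial_pD_1(p,q)$. The same formula holds for the $g_1$-geodesic from $p$ to $q$, which is therefore the geodesic of $\Phi(v)$. The last claim follows because $t(v)+t(-v)=D_i(p,q)$ for both metrics.
\end{proof}

In particular the renormalized lengths agree as functions of $(p,\eta)$ for large $|\eta|$. By \cite[Theorem 2]{ggsu}, this implies that $g_1-g_2=\cO(\rho^\infty)$ after pulling back $g_2$ by a diffeomorphism which fixes the boundary. We can take this diffeomorphism supported in a collar and isotopic to the identity relative to the boundary, so that the marking is unchanged. We also have $h_1=h_2$, since rescaling at a boundary point gives $D_i(p,q)=2\ln d_{h_i}(p,q)+o(1)$ as $q\to p$. From now on, the metrics and their collar coordinates agree to infinite order at $\partial M$.

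\subsection{The focal deviation}

For $v\in\cU$, consider the Lagrangian plane $\Lambda_v:=d\Phi(\cV_v)$ along the geodesic of $\Phi(v)$. Set
\[ m(v):=\mu(d\Phi(e_1),d\Phi(e_2)), \]
where $(e_1,e_2)$ is an orthonormal basis of $\cV_v$.

\begin{lemm}\label{lem:infty}
If $v\in\cU$ and $\rho(v)$ is small, then $\Lambda_v$ has two focal times, and they are $\cO(\rho(v)^\infty)$ uniformly in $v$.
\end{lemm}

\begin{proof}
By Lemma \ref{lem:flip} we may assume that $d\rho(v)\geq0$. Let $I$ rescale $g_2$-unit vectors to $g_1$-unit vectors, and set $\Phi_s:=\varphi^1_s\circ I\circ\varphi^2_{-s}$. Then
\[ \partial_s\Phi_s=d\varphi^1_s\,(X_1\circ I-dI(X_2))\circ\varphi^2_{-s}. \]
Both metrics have bounded geometry, so the first two derivatives of the flows are $\cO(e^{Cs})$ in the Sasaki metrics. By (\ref{eq:decay}), $\partial_s\Phi_s$ and its first derivatives are $\cO(e^{Cs}(\rho(v)e^{-s})^k)$ near $v$, for every $k$. Hence $\Phi_s$ converges in $\mathcal C^1$ near $v$, to a map which is $\cO(\rho(v)^\infty)$-close to $I$.

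The backward orbits of a vector and of its image under this limit approach each other faster than any exponential. They therefore have the same coordinates $(p,\eta,t)$, and the limit is $\Phi$. Thus $\Lambda_v$ is $\cO(\rho(v)^\infty)$-close to the vertical plane. For $t$ near $0$, the map $J'(t)\mapsto J(t)$, $J\in\Lambda_v$, is symmetric, and its derivative in $t$ is close to the identity. Each of its two eigenvalues thus vanishes at a time which is $\cO(\rho(v)^\infty)$.
\end{proof}

\begin{lemm}\label{lem:ode}
For every $v\in\cU$, the plane $\Lambda_v$ has two focal times $t_1(v)\leq t_2(v)$, which are locally Lipschitz along the flow. The \emph{focal deviation} $\psi:=t_1+t_2$ satisfies
\be\label{eq:ode} X_2\psi\geq\frac2m-2. \ee
If $t_1<t_2$ and equality holds, then $X_2t_1=X_2t_2$.
\end{lemm}

\begin{proof}
Fix $(p,\eta)$, and let $A_1,A_2$ be the increasing families of Lemma \ref{lem:vertical} for the two metrics. If $t(v)=s$, the focal times of $\Lambda_v$ are the numbers $t-s$ such that $A_1(t)-A_2(s)$ is singular. By Lemma \ref{lem:infty}, we have $A_1(s-1)<A_2(s)<A_1(s+1)$ for large $|s|$. By monotonicity, every $A_2(s)$ lies strictly between two values of $A_1$. Hence each eigenvalue of $A_1(t)-A_2(s)$ vanishes exactly once. Since $A_1'>0$, it does so at a time which is locally Lipschitz in $s$.

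Suppose that $t_1<t_2$. Let $e_j\in\cV_v$ be a unit vector such that $J_j:=d\Phi(e_j)$ vanishes at $t_j$, and let $r_j:=|J_j'(t_j)|$. Differentiating the simple eigenvalue and using Lemma \ref{lem:vertical}, we find $1+X_2t_j=r_j^{-2}$. Since $|e_1\wedge e_2|\leq1$, Lemma \ref{lem:product} gives $m\geq\mu(J_1,J_2)\geq r_1r_2$. Therefore
\[ 2+X_2\psi=r_1^{-2}+r_2^{-2}\geq\frac{2}{r_1r_2}\geq\frac2m, \]
and equality requires $r_1=r_2$.

If $t_1=t_2$, then $A_1(t)=A_2(s)$ at $t=s+t_1$. In this case $2+X_2\psi=\tr(A_1'(t)^{-1}A_2'(s))$ and $m^{-2}=\det(A_1'(t)^{-1}A_2'(s))$, so (\ref{eq:ode}) holds again.
\end{proof}

\section{Monotone spheres}\label{sect:mono}

In this section and the next, $N$ is any manifold as in Section \ref{ssect:focal}. For $w\in SN$, let $w^\pm\in\partial_\infty N$ be the endpoints of $\gamma_w$, and set
\[ u_w^\pm(y):=\lim_{t\to+\infty}d(y,\gamma_w(\pm t))-t. \]
These Busemann functions are $\mathcal C^2$, and their Hessians lie between $a$ and $b$ on the tangent planes of the horospheres \cite{hi}. If $w^-\neq w'^+$, then $u_w^-+u_{w'}^+$ attains its minimum on the geodesic joining these two points. Otherwise its infimum is $-\infty$.

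We will also use a standard comparison. If two points at infinity are seen from $y$ under an angle $\pi-\vartheta$ which is bounded away from zero, then the geodesic joining them passes within $\cO(\vartheta)$ of $y$.

We call a compact set $\cL\subset SN$ a \textit{monotone sphere} if:
\begin{enumerate}
\item[(M1)] $\inf_N(u_w^-+u_{w'}^+)\leq0$ for all $w,w'\in\cL$;
\item[(M2)] there is a continuous map $\ell$ from the two-sphere to $\cL$ such that the map $\ell^-$, with values in $\partial_\infty N$, has non-zero degree.
\end{enumerate}
The fibers $S_yN$ are examples. Both conditions are preserved by the geodesic flow.

\begin{theo}\label{th:focal}
A monotone sphere $\cL$ is a Lipschitz Legendrian submanifold of $SN$, and
\[ \int_{\cL}\mu\leq4\pi. \]
\end{theo}

The fibers show that the constant is sharp. We prove the first assertion here, and the inequality in Section \ref{sect:area}.

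\subsection{Plane waves}

Busemann functions need not depend smoothly on their center. We replace them by distances to small, almost flat discs placed far away.

Fix $T>2$, and a ball $\cB$ of center $o$ which contains the $(T+2)$-neighborhood of $\pi(\cL)$. Let $\Ss$ be the sphere of center $o$ and large radius $R$. For $\theta\in\Ss$, set
\[ \Pi_\theta:=\{\exp_\theta\zeta\ :\ \zeta\in T_\theta\Ss,\ |\zeta|\leq\delta\},\qquad\beta(y,\theta):=d(y,\Pi_\theta). \]
By bounded geometry, we can choose $\delta>0$ independent of $R$ so that the following two properties hold.
\begin{enumerate}
\item[(a)] The shape operator of $\Pi_\theta$ has norm at most $a/4$.
\item[(b)] Let $u$ be a Busemann function, or the distance to a point at distance at least $1$ from $\Pi_\theta$. If $\nabla u$ makes an angle at most $\delta$ with the normal line at some point of $\Pi_\theta$, then $u\circ\exp_\theta$ has Hessian at least $a/2$ on the disc.
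\end{enumerate}
As $R\to\infty$, the geodesics from points $y\in\overline\cB$ to $\theta$ become normal to $\Ss$. By (b), for large $R$ the point $y$ has a unique nearest point $\exp_\theta\zeta$ on $\Pi_\theta$, which we call its \textit{foot}. It is a non-degenerate minimum of the distance, and $\zeta\to0$ uniformly as $R\to\infty$. Thus $\beta$ is smooth, $|\nabla_y\beta|=1$, and for each $\theta$ the pair $(\zeta,\beta)$ is a system of coordinates on $\cB$.

The covector $\xi:=\partial_\theta\beta$ is the normal velocity of the disc at the foot, so it depends only on $(\theta,\zeta)$. As a function of $\zeta$, it is bounded in $\mathcal C^2$ independently of $R$. Its differential at $\zeta=0$ is minus the second fundamental form of $\Ss$, and this form is at least $a$. After decreasing $\delta$, the map $\zeta\mapsto\xi$ is therefore an embedding. It follows that
\[ P:=\partial_\theta\nabla_y\beta:T_\theta\Ss\to(\nabla_y\beta)^\perp \]
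is invertible. So $\theta\mapsto\nabla_y\beta(y,\theta)$ is a covering of $S_yN$, hence a diffeomorphism. We obtain an open embedding
\[ j:S\cB\to T^*\Ss\times\R,\qquad\nabla_y\beta(y,\theta)\mapsto(\theta,\partial_\theta\beta(y,\theta),\beta(y,\theta)). \]
In the coordinates $(\theta,\xi,f)$ of the target, the flow is the translation in $f$, and $\lambda=df-\xi\cdot d\theta$. In the rest of this section, constants may depend on $R$.

\begin{lemm}\label{lem:sandwich}
For $R$ large there is $c>0$ such that, if $j(w)=(\theta,\xi,f)$ and $y\in\cB$, then
\[ -u_w^+(y)+c\,d(y,\gamma_w)^2\leq\beta(y,\theta)-f\leq u_w^-(y)-c\,d(y,\gamma_w)^2. \]
\end{lemm}

\begin{proof}
The geodesic $\gamma_w$ leaves $\Pi_\theta$ orthogonally at $z:=\gamma_w(-f)$. By (b),
\be\label{eq:gap} u_w^\pm(z')\geq\pm f+c\,d(z,z')^2,\qquad z'\in\Pi_\theta. \ee
If $z'$ is the foot of $y$, then $\beta(y,\theta)=d(y,z')\geq u_w^+(z')-u_w^+(y)$. On the other hand, the ray from $y$ to $w^-$ is asymptotic to $\gamma_w$. For large $R$ it therefore crosses $\Pi_\theta$ at a point $z''$, and $\beta(y,\theta)\leq d(y,z'')=u_w^-(y)-u_w^-(z'')$. The normal field of $\Pi_\theta$ and the field $\nabla u_w^-$ are Lipschitz, so $d(y,\gamma_w)\leq C\min(d(z,z'),d(z,z''))$. Both inequalities now follow from (\ref{eq:gap}).
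\end{proof}

\subsection{The generating function}

\begin{lemm}\label{lem:graph}
There is $F\in\mathcal C^{1,1}(\Ss)$ such that $j(\cL)=\{(\theta,dF(\theta),F(\theta)):\theta\in\Ss\}$.
\end{lemm}

\begin{proof}
Seen from $o$, the points $\theta(w)$ and $w^-$ are uniformly close for $w\in\cL$ when $R$ is large. By (M2), $\theta\circ\ell$ has non-zero degree, so $\theta$ maps $\cL$ onto $\Ss$.

Let $w,w'\in\cL$ have coordinates $(\theta,\xi,f)$ and $(\theta',\xi',f')$, with $\Delta:=|\theta'-\theta|$ small in a chart of $\Ss$. Then $w^-$ and $w'^-$ are seen from $\pi(w')$ under a small angle. So the geodesic from $w^-$ to $w'^+$ contains a point $y$ within distance $1$ of $\pi(w')$. By (M1), $u_w^-(y)\leq-u_{w'}^+(y)$. With $e:=d(y,\gamma_w)$ and $e':=d(y,\gamma_{w'})$, Lemma \ref{lem:sandwich} gives
\[ f'-f\leq\beta(y,\theta')-\beta(y,\theta)-c(e^2+e'^2). \]
Now $\partial_\theta\beta(y,\theta)=\xi+\cO(e)$ and $\partial_\theta\beta(y,\theta')=\xi'+\cO(e')$. In particular $|\xi'-\xi|\leq C(\Delta+e+e')$. By Taylor's formula,
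\[ f'-f\leq\xi\cdot(\theta'-\theta)+C'\Delta^2-c'|\xi'-\xi|^2 \]
for some $c'>0$. We add the same inequality with $w$ and $w'$ exchanged, and obtain $|\xi'-\xi|\leq C''\Delta$. The two inequalities then give $f'-f=\xi\cdot(\theta'-\theta)+\cO(\Delta^2)$.
\end{proof}

Thus $\cL$ is a Lipschitz Legendrian sphere. The following notation applies to $F$ at its points of twice differentiability, and also to any smooth function $\mathcal C^1$-close to $F$.

Let $\gamma_\theta$ be the geodesic with initial vector $j^{-1}(\theta,dF(\theta),F(\theta))$, and set
\[ f_y:=\beta(y,\cdot)-F,\qquad y\in\cB. \]
Since $j$ is injective, for $|t|\leq T$ the point $\theta$ is a critical point of $f_y$ with value $t$ if and only if $y=\gamma_\theta(t)$. Let $Q(t)$ be the Hessian of $f_y$ at this point. Let $Y(t):=\partial_\theta\gamma_\theta(t)$, a map from $T_\theta\Ss$ to $\dot\gamma_\theta(t)^\perp$. It solves the Jacobi equation $Y''+\mathcal RY=0$, where $\mathcal R\leq-a^2$. Differentiating the critical point equation once in $\theta$, and the equation $|\nabla_y\beta|^2=1$ twice, we get
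\be\label{eq:Q} Q=-P^TY,\qquad Q'=-P^TP<0. \ee
Determinants are taken with respect to a fixed area form $d\theta$ on $\Ss$, and $\dot\gamma_\theta^\perp$ is oriented so that $\det P>0$.

\begin{lemm}\label{lem:tangent}
Suppose that the function $F$ of Lemma \ref{lem:graph} is twice differentiable at $\theta$, and let $|t|\leq T$. Then $\det Y'(t)>0$. If $tQ(t)$ is positive definite, then $|\det Y(t)|\leq e^{-2a|t|}|\det Y(0)|$.
\end{lemm}

\begin{proof}
We first show that $Y'$ is invertible at all real times. Otherwise, after flowing $\cL$, there are $w,w_\eps\in\cL$ such that, in normal coordinates $x$ at $\pi(w)$,
\[ x_\eps:=\pi(w_\eps)=\eps J+o(\eps),\qquad w_\eps=w+o(\eps),\qquad 0\neq J\perp w. \]
For $|x|=\cO(\eps)$, the lower bound on the Hessians gives
\[ u_w^-(x)+u_{w_\eps}^+(x)\geq\langle w,x_\eps\rangle+\frac a2\big(|x^\perp|^2+|x^\perp-\eps J|^2\big)-o(\eps^2), \]
where $x^\perp$ is the component orthogonal to $w$. The same bound holds for $u_{w_\eps}^-+u_w^+$, with $-\langle w,x_\eps\rangle$ in place of $\langle w,x_\eps\rangle$. Both functions attain their minimum within $\cO(\eps)$ of the origin. The sum of the two minima is thus at least $\frac a2\eps^2|J|^2-o(\eps^2)$, which contradicts (M1).

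Hence $W:=Y(Y')^{-1}$ is a symmetric solution of $W'=1+W\mathcal RW$ on all of $\R$, and $W'\leq1-a^2W^2$. An eigenvalue below $-1/a$ would blow up in the future, and an eigenvalue above $1/a$ in the past. So $\|W\|\leq1/a$.

Let $U:=\nabla_y^2\beta$ along $\gamma_\theta$, from the foot onwards. Then $P=Y'-UY$. We use this formula to define $P$, and $Q=-P^TY$, back to the foot. The Riccati equation for $U$ gives $P'=-UP$, so $P$ remains invertible and (\ref{eq:Q}) remains true. We have
\[ P=(1-UW)Y',\qquad -Q=Y'^T\,W(1-UW)\,Y'. \]
At the foot, $\|UW\|\leq1/4$ by (a). Therefore $\det Y'>0$ there, and hence at all times. For the same reason, $-Q$ and $Y'^TY=Y'^TWY'$ have the same signature at the foot. These two forms are strictly increasing and have the same kernel, namely $\ker Y$. So they have the same signature at all later times.

If $t>0$ and $Q(t)>0$, it follows that $-1/a\leq W<0$ on $[0,t]$. On this interval $(\ln|\det Y|)'=\tr W^{-1}\leq-2a$. The case $t<0$ is symmetric.
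\end{proof}

\section{Estimating the focal area}\label{sect:area}

In Sections \ref{ssect:type} to \ref{ssect:gb}, $F$ is a smooth function $\mathcal C^1$-close to that of Lemma \ref{lem:graph}.

\subsection{The type of a ray}\label{ssect:type}

A non-degenerate saddle of $f_y$ with value $t$ has two descending sectors. We call it a \textit{loop saddle} if they lie in the same component of $\{f_y<t\}$, and a \textit{merging saddle} otherwise. We attach two signs to each non-degenerate critical point:
\[
\begin{array}{c|cccc}
 & \text{minimum} & \text{merging saddle} & \text{loop saddle} & \text{maximum}\\ \hline
\iota & -1 & +1 & -1 & +1\\
\sigma & -1 & -1 & +1 & +1
\end{array}
\]
By (\ref{eq:Q}), $\sigma=\iota\,\sgn\det Y$.

Since $Q$ decreases, there is a closed interval $I(\theta)\subset[-T,T]$, possibly a point, such that $Q$ is positive before it, indefinite in its interior and negative after it. Its endpoints depend continuously on the $2$-jet of $F$ at $\theta$. If there are two focal times in $(-T,T)$, then $I(\theta)=[t_1,t_2]$.

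\begin{lemm}\label{lem:once}
For each $\theta$ there is $\tau(\theta)\in I(\theta)$ such that $\sigma(\theta,t)=\sgn(t-\tau(\theta))$ for almost every $t\in[-T,T]$.
\end{lemm}

\begin{proof}
As $\beta$ is $1$-Lipschitz in $y$, the function $f_{\gamma_\theta(t)}(\theta')-t$ is non-increasing in $t$ for every $\theta'$. The open sets $\{f_{\gamma_\theta(t)}<t\}$ therefore increase with $t$. So do the two descending sectors at $\theta$, while $t$ is interior to $I(\theta)$. Once the sectors are connected to each other, they remain so.
\end{proof}

\subsection{The flux of the Einstein tensor}

Let $G:=\mathrm{Ric}-\frac12\mathrm{Scal}\cdot g$. It is divergence-free. In dimension three, $G(w,w)=-K(w^\perp)$ for a unit vector $w$, so $a^2\leq G\leq b^2$. It also follows that $-\mathcal R$ is the adjugate of the restriction of $G$ to $\dot\gamma_\theta^\perp$.

Where $Y$ is invertible, the critical value $t$ is locally a smooth function $c(y)$. Its gradient is $\dot\gamma_\theta$, and its Hessian is $Y'Y^{-1}$ on $\dot\gamma_\theta^\perp$. Since $\tr\adj=\tr$ for $2\times2$ matrices,
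\be\label{eq:einstein} \partial_t\det Y'=\tr\big(\adj Y'\cdot\adj G\cdot Y\big)=\tr\big(\adj Y\cdot G\,Y'\big)=\det Y\cdot\Div(G\nabla c). \ee

Fix an even function $\chi\in\mathcal C_c^\infty(-T,T)$ which is equal to $1$ on $[-T+1,T-1]$ and non-increasing on $[0,T]$.

\begin{lemm}\label{lem:flux}
For $F$ in a residual set of smooth functions,
\be\label{eq:flux} \int_\Ss\int_{-T}^T\sigma\,\Big(\chi\,\partial_t\det Y'+\chi'\,G(\dot\gamma_\theta,\dot\gamma_\theta)\det Y\Big)\,dt\,d\theta\geq0. \ee
\end{lemm}

\begin{proof}
By changing $F$ one can move freely the jets of $f_y$ at any finite set of points. The multijet transversality theorem therefore applies to the three-parameter family $(f_y)$ and to the usual stratification of functions \cite{ce}. For generic $F$, all critical points have finite multiplicity, so their number is bounded for $y\in\overline\cB$. Moreover, outside a closed set $E$ which is covered by countably many smooth curves, $f_y$ is of one of three kinds:
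\begin{enumerate}
\item[(i)] it is a Morse function with distinct critical values;
\item[(ii)] its critical values are distinct and exactly one critical point is degenerate, of birth-death type;
\item[(iii)] it is a Morse function and exactly two critical points have the same value.
\end{enumerate}
Cases (ii) and (iii) occur along smooth surfaces, because $P$ is invertible and $\theta\mapsto\nabla_y\beta$ is injective.

In case (i), let $c_i(y)$ be the critical values, with signs $\iota_i$, and define
\[ Z:=\sum_i\iota_i\,\chi(c_i)\,G\nabla c_i. \]
This is a bounded vector field with compact support in $\cB$. By (\ref{eq:einstein}) and the change of variables $y=\gamma_\theta(t)$, its pointwise divergence is integrable, and its integral is the left-hand side of (\ref{eq:flux}). The distributional divergence has integral zero. It is thus enough to show that the distributional divergence is at most the pointwise one.

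Near a point of kind (ii), two critical points are born and the others keep their types. If the new points are a minimum and a saddle, the saddle joins the small new component to another one, so it is merging. If they are a saddle and a maximum, the descending sectors meet around the small new hill, so it is a loop saddle. In both cases the new points have opposite signs $\iota$. Their values and gradients coincide at birth. Hence $Z$ is continuous across the surface, which carries no divergence.

Near a point of kind (iii), let $c_1,c_2$ be the two values which cross. Types can change only if both critical points are saddles. Regard them as two edges, added one after the other to the set of components of the sublevel set just below their common value. An edge is merging when its ends are not already connected. The types depend on the order only when both edges join the same two distinct components. In that case the lower saddle is merging and the upper one is a loop saddle. Their contribution to $Z$ is
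\[ -\sgn(c_1-c_2)\,\big(\chi(c_1)G\nabla c_1-\chi(c_2)G\nabla c_2\big). \]
With $n:=\nabla c_1-\nabla c_2$, the divergence carried by the surface $\{c_1=c_2\}$ has density $-2\chi(c_1)G(n,n)/|n|\leq0$.

Finally, $E$ has zero two-dimensional Hausdorff measure. So there are cutoff functions with values in $[0,1]$ which vanish near $E$, tend to $1$ almost everywhere, and have gradients tending to $0$ in $L^1$. As $Z$ is bounded, $E$ does not contribute.
\end{proof}

\subsection{The Gauss--Bonnet formula}\label{ssect:gb}

For fixed $t$, consider the plane bundle $\dot\gamma_\theta(t)^\perp$ over $\Ss$, with the projected connection. By the Gauss equation, its curvature form is $\kappa\,d\theta$, where
\[ \kappa:=\det Y'-G(\dot\gamma_\theta,\dot\gamma_\theta)\det Y. \]
The map $P$ identifies this oriented bundle with $T\Ss$. Hence $\int_\Ss\kappa\,d\theta=4\pi$ for every $t$, even though the front may be singular.

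The bracket in (\ref{eq:flux}) is equal to $\partial_t(\chi\det Y')-\chi'\kappa$. We have $-\sigma\chi'=|\chi'|(1-2\cdot\mathbf 1_{\{\sigma t<0\}})$ and $\int|\chi'|=2$. By Lemma \ref{lem:once}, inequality (\ref{eq:flux}) becomes
\[ \int_\Ss(\chi\det Y')(\tau(\theta))\,d\theta\leq4\pi-\iint_{\{\sigma t<0\}}|\chi'|\,\kappa\,dt\,d\theta. \]
If $\sigma t<0$ and $\det Y>0$, the critical point is a minimum with $t>0$ or a maximum with $t<0$. In other words $tQ>0$. We conclude that
\be\label{eq:smooth} \int_\Ss\min_{I(\theta)}(\chi\det Y')\,d\theta\leq4\pi+\iint|\chi'|\Big(\max(-\det Y',0)+b^2\,\mathbf 1_{\{tQ>0\}}\det Y\Big)\,dt\,d\theta. \ee

\subsection{Proof of Theorem \ref{th:focal}}

Let $F$ again be the function of Lemma \ref{lem:graph}. By mollifying and perturbing it, we obtain generic smooth functions which converge to $F$ in $\mathcal C^1$, and whose Hessians are bounded and converge almost everywhere. The integrands in (\ref{eq:smooth}) are continuous functions of the $2$-jet, since $\det Y$ vanishes when $Q$ is singular. By dominated convergence, (\ref{eq:smooth}) holds for $F$ itself.

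We now apply Lemma \ref{lem:tangent}. The integrand on the left is non-negative, and it is the density of $\mu$ wherever there are two focal times in $[-T+1,T-1]$. On the right, the first term in the bracket vanishes and the second is exponentially small. Thus
\[ \int_{\cL\cap\{|t_1|,|t_2|\leq T-1\}}\mu\leq4\pi+2b^2e^{-2a(T-1)}\int_\Ss|\det Y(0)|\,d\theta. \]
The last integral is the area, with multiplicity, of the Lipschitz map $\pi|_\cL$. It is finite and does not depend on $T$ or on the coordinates. We let $T\to\infty$. \qed

\section{End of the proof}\label{sect:end}

We return to the setting of Section \ref{sect:conj}. For almost every $x\in\wt M$, the open set $\cU_x:=\cU\cap S_x\wt M$ has full measure in the $g_2$-unit sphere at $x$.

\begin{lemm}\label{lem:fiber}
For such a point $x$, the closure $\cL$ of $\Phi(\cU_x)$ is a monotone sphere, and $\int_{\cU_x}m\,dv\leq4\pi$.
\end{lemm}

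\begin{proof}
Let $v,v'\in\cU_x$. Let $p$ be the initial point of $\gamma_v$ and $q$ the final point of $\gamma_{v'}$; we may assume that $p\neq q$. By Lemma \ref{lem:flip}, $u^-_{\Phi(v)}=b_p-t(v)$ and $u^+_{\Phi(v')}=b_q-t(-v')$. The broken $g_2$-geodesic through $x$ and (\ref{eq:d1}) give
\[ \min(b_p+b_q)=D_1(p,q)=D_2(p,q)\leq t(v)+t(-v'). \]
This is (M1), and it passes to the closure.

By the Morse lemma, the geodesics of $\Phi(\cU_x)$ pass within a bounded distance of $x$. Fix $v_0\in\cU_x$. For every $v\in\cU_x$, one of the two points $\Phi(\pm v_0)^+$ is seen from $x$ at an angle from $\Phi(v)^-$ which is bounded below. Then (M1) gives $u^-_{\Phi(v)}(x)\leq C$. Replacing $v$ by $-v$ gives $u^+_{\Phi(v)}(x)\leq C$. The base point of $\Phi(v)$ thus stays in a bounded set, and $\cL$ is compact.

If $w$ and $\varphi_sw$ both lie in $\cL$, then (M1) forces $s=0$. So an element of $\cL$ is a continuous function of its pair of endpoints. By the Morse lemma again, the endpoints of $\gamma_v$ in $\partial_\infty N$ are continuous on the whole sphere $S_x\wt M$. Hence $\Phi|_{\cU_x}$ extends to a continuous map $\ell:S_x\wt M\to\cL$. The map $\ell^-$ is the uniform limit, as $s\to\infty$, of the radial projections from $x$ of the embedded spheres $v\mapsto\gamma_v(-s)$. These spheres enclose $x$, so $\ell^-$ has degree $\pm1$. This is (M2).

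Finally, $\Phi$ embeds $\cU_x$ smoothly in $\cL$ and pulls $\mu$ back to $m\,dv$. The bound follows from Theorem \ref{th:focal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The functions $m$ and $\psi$ descend to $M$. Let $M_\eps:=\{\rho\geq\eps\}$, whose boundary has area $\cO(\eps^{-2})$. We integrate (\ref{eq:ode}) along the untrapped orbits with Santal\'o's formula for $g_2$. Trapping is negligible, so Lemma \ref{lem:infty} gives
\[ \int_{SM_\eps}(1-m)+\int_{SM_\eps}\frac{(m-1)^2}{m}=\int_{SM_\eps}\Big(\frac1m-1\Big)\leq\frac12\int_{SM_\eps}X_2\psi=\cO(\eps^\infty). \]
The first term is non-negative by Lemma \ref{lem:fiber}. Letting $\eps\to0$, we find that $m=1$ almost everywhere.

Along almost every orbit, $\psi$ is then non-decreasing and tends to zero at both ends. So it vanishes, and equality holds in (\ref{eq:ode}). By Lemma \ref{lem:ode}, $t_2-t_1$ is constant on each interval where it is positive. It is continuous and tends to zero at infinity, so $t_1=t_2=0$. This means that $d\Phi$ maps the vertical bundle to the vertical bundle. By continuity, this holds on all of $\cW_2$.

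Consequently $\Phi^{-1}$ locally covers a local diffeomorphism $\phi$ of the base. Since it conjugates the flows, $d\phi(w)=\Phi^{-1}(w)$. The quadratic forms $\phi^*g_2$ and $g_1$ thus agree on an open cone, and $\phi$ is a local isometry.

For $p\in\partial\wt M$, set
\[ \Psi_p(y):=\pi\big(\Phi^{-1}(\nabla b_p(y))\big),\qquad y\in N. \]
Near each point, $\Psi_p$ is one of the maps $\phi$. It is a local isometry between complete simply connected manifolds, hence an isometry from $(\wt M,g_1)$ to $(\wt M,g_2)$. Isometries which agree on an open set are equal, so $\Psi_p$ depends only on the component $\Omega$ of $\partial\wt M$ which contains $p$.

This isometry sends each $g_1$-geodesic issued from $\Omega$ to the $g_2$-geodesic with the same data $(p,\eta)$. By Lemma \ref{lem:flip}, the two geodesics have the same final point for almost all data. The extension of $\Psi_p$ to $\partial_\infty N$ therefore fixes a dense set, and it is the identity. There is at most one isometry with this property. Hence $\Psi:=\Psi_p$ is independent of $p$, commutes with $\pi_1(M)$, and descends to $M$.

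Taking $\eta=0$, we see that $\Psi$ maps the point with coordinates $(\rho,y)$ in the collar (\ref{eq:normal}) of $g_1$ to the point with the same coordinates in the collar of $g_2$. So $\Psi$ is smooth up to the boundary, where it is the identity.
\end{proof}

\section{The compact setting}\label{sect:compact}

\subsection{Proof of Theorem \ref{th:compact}}\label{ssect:ext}

Near a strictly convex boundary, the distances between nearby boundary points determine the Taylor series of the metric in normal coordinates \cite{lsu}. We may thus assume that $g_1$ and $g_2$ agree to infinite order on $\partial M$. We attach the same end to both.

Extend $g_1$ slightly as $dr^2+k_r$, $0\leq r\leq2\delta$, with negative curvature and $\partial_rk_r>0$. Modify $k_r$ for $r\geq\delta$ so that $\partial_rk_r\geq0$ and $k_r$ is constant for $r\geq2\delta$. Consider $dr^2+f(r)^2k_r$, where $f$ is convex and equal to $1$ near $0$. Let $e_1,e_2$ be orthonormal and tangent to a slice. We write the curvature form in the basis $(\partial_r\wedge e_1,\ \partial_r\wedge e_2,\ f\,e_1\wedge e_2)$. By the Riccati, Codazzi and Gauss equations, its matrix is at most the matrix obtained for $f\equiv1$, minus $\mathrm{diag}(f''/f,\ f''/f,\ f'^2)$.

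Choose $f=2e^{\nu(r-\delta)}$ for $r\geq\delta$, with $\nu$ large. Then the curvature is negative everywhere, and the slices are strictly convex. After multiplication by $\nu^2$, both extended metrics are asymptotically hyperbolic, with $\rho=e^{-\nu r}$.

The two distances in the universal cover agree between points of the end, since the marked boundary distances agree. In particular $D_1=D_2$. An untrapped $g_2$-geodesic of $M$ is minimizing in its homotopy class. By the first variation formula, it has the same initial and final vectors as the $g_1$-geodesic in that class. Its extension is therefore minimizing, as are the geodesics which avoid $M$. By density, all geodesics of the extension of $g_2$ are minimizing in the universal cover, so there are no conjugate points.

Theorem \ref{th:main} now applies. The isometry which it provides is the identity near infinity, hence on the whole end. It restricts to the required isometry of $M$. \qed

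\subsection{Proof of Theorem \ref{th:lens}}

Let $\mathcal P_i$ be the groupoid of homotopy classes of paths of $M_i$ with endpoints on the boundary. Each non-trivial class contains a unique geodesic. The lens data therefore give a homeomorphism $\mathrm h:\mathcal P_1\to\mathcal P_2$ which preserves endpoints, lengths, units and inverses.

It suffices to show that $\mathrm h$ preserves products. Indeed, $M_2$ is aspherical, so $\mathrm h$ is then induced by a map $M_1\to M_2$ which is the identity on the boundary and an isomorphism on $\pi_1$. Both manifolds are $P^2$-irreducible and have non-empty boundary. By Waldhausen's theorem \cite[Theorem 13.6]{he}, such a map is homotopic to a diffeomorphism relative to the boundary. Theorem \ref{th:compact} then concludes.

\smallskip
\textit{Case (1).} A triple of points of $\partial\wt M_1$ defines three classes whose product is trivial. The condition that the product of their images be trivial is open and closed in the triple. Two of the three points lie in the same component of $\partial\wt M_1$, so we can move them together. The condition then holds because $\mathrm h$ preserves units and inverses.

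\smallskip
\textit{Case (2).} The lens data determine the distances between nearby boundary points, so we can attach the same end to both manifolds as in Section \ref{ssect:ext}. The identity over the end extends along the flows to a smooth conjugacy $\Theta$ from $g_1$ to $g_2$. It is defined outside the sets $K_1,K_2$ of vectors trapped in both time directions. We claim that $d\Theta$ is bounded. By time reversal and density, it is enough to bound it on the unstable space of an untrapped vector $v\in SM_1$.

We use the classical distortion estimate for bunched contractions. For each metric, a pinching with $b<2a$ holds on a neighborhood of $M_i$. Consider an orbit segment $\varphi_{[-n,0]}(z)$ which spends all but a bounded time in a smaller neighborhood. Along it, the flow expands unstable vectors in time $k$ by a factor between $C^{-1}e^{ak}$ and $Ce^{bk}$. Let $f$ be the restriction of $\varphi_{-n}$ to the ball of small fixed radius $r$ about $z$ in its unstable leaf. We read $f$ in normal coordinates centered on the orbit of $z$, and write it as a composition of time-one maps. Telescoping gives
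\be\label{eq:distortion} \|df(0)^{-1}df(\zeta)-1\|\leq C\sum_{k\geq0}e^{(b-2a)k}|\zeta|\leq\frac12,\qquad|\zeta|\leq r. \ee
So the image of $f$ lies between the ellipses $\frac r2\,df(0)(\mathbb D)$ and $2r\,df(0)(\mathbb D)$, where $\mathbb D$ is the unit disc.

Vectors which escape in the future are dense in every unstable leaf. By compactness, there is a vector $z$ in the leaf of $v$, within distance $r$ of $v$, which is outside $M_1$ after a uniformly bounded time. Then $d\Theta(z)$ is bounded. Choose the integer $n$ so that $\varphi_{-n}v$ enters $M_1$ after a time between $1$ and $2$. If $r$ is small, $\Theta$ is the identity near $\varphi_{-n}v$, and the unstable leaves of the two metrics coincide there.

Let $f_1$ and $f_2$ be the maps above for $z$ and $\Theta(z)$. Then $df_1(0)=df_2(0)\,d\Theta(z)$, so $\varphi_{-n}v$ lies in $C\,df_2(0)(\mathbb D)$. For a large fixed integer $k$, this ellipse is contained in the inner ellipse of $\varphi^2_{-(n-k)}$ at $\Theta(\varphi_{-k}z)$. (If $n\leq k$, the bound on $d\Theta(v)$ is immediate.) Hence $\Theta(\varphi_{-k}v)$ is within distance $r$ of $\Theta(\varphi_{-k}z)$ in its leaf. Applying (\ref{eq:distortion}) to both metrics, we get $\|d\Theta(v)\|\leq C\|d\Theta(z)\|$ on the unstable spaces. This proves the claim.

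Two nearby untrapped vectors $v,v'$ are joined by a path of length $\cO(d(v,v'))$, made of an arc in the unstable leaf of $v$, an orbit arc, and an arc in the stable leaf of $v'$. This path avoids $K_1$. So $\Theta$ is Lipschitz on a dense set, and the same holds for its inverse. It therefore extends to a homeomorphism $SM_1\to SM_2$ which is the identity over the boundary. The fibers of $SM_i$ are simply connected, so this homeomorphism induces an isomorphism of groupoids $\mathcal P_1\to\mathcal P_2$. This isomorphism is $\mathrm h$, because $\Theta$ maps each geodesic to the geodesic with the same lens data. \qed

\end{document}
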